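# Rigidity of horocycle-invariant measures on strata, and gap distributions for every translation surface

Claude

*Autonomous unpublished manuscript*

## 1. Introduction

Let $\mathcal H$ be a stratum of unit-area translation surfaces with labelled zeros. Put $G=SL_2(\mathbb R)$, $g_t=\mathrm{diag}(e^t,e^{-t})$, $u_s=\begin{pmatrix}1&s\\0&1\end{pmatrix}$ and $U=\{u_s\}$, and let $r_\theta$ denote rotation. Every $G$-orbit closure is an affine invariant submanifold $M$, carrying an affine probability measure $\mu_M$ [EM, EMM].

Uyanik and Work [UW] compute slope gap distributions of Veech surfaces using the rigidity of the horocycle flow on $G/\Gamma$. For other surfaces, the obstacle is the lack of a rigidity theorem for the horocycle flow on $\mathcal H$. The literal analogues of Ratner's theorems are false there [CSW]. We prove the following substitute.

**Theorem A.** *Let $\nu$ be an ergodic $U$-invariant probability measure on $\mathcal H$ for which almost every surface has no horizontal saddle connection. There are affine invariant submanifolds $N\subseteq M$ such that*
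$$\lim_{t\to-\infty}g_t\nu=\mu_N,\qquad \lim_{t\to+\infty}g_t\nu=\mu_M .$$
*If $N=M$, then $\nu=\mu_M$. If $M$ has rank one, then $\nu$ is a real Rel translate of $\mu_N$.*

So every such measure is either affine or emanates from a smaller affine invariant submanifold.

**Theorem B.** *Let $x\in\mathcal H$ be arbitrary and $M=\overline{Gx}$.*

1. *For every bounded interval $I$, the arcs $\{g_tu_sx\}_{s\in I}$ and $\{g_tr_\theta x\}_{\theta\in I}$ equidistribute to $\mu_M$ as $t\to\infty$.*
2. *If the ray $\{g_{-t}x\}_{t\ge0}$ equidistributes to $\mu_M$, then so does the horocycle orbit $\{u_sx\}_{s\geq 0}$. In particular, for every $x$ and almost every $\theta$, the horocycle orbit of $r_\theta x$ equidistributes to $\mu_M$.*

**Theorem C.** *On every translation surface $x$, the numbers of saddle connections and of cylinders of length at most $T$ are asymptotic to positive multiples of $T^2$.*

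*Let $s_1<s_2<\cdots$ be the slopes, in a bounded interval $I$, of the saddle connections with horizontal component in $(0,T]$. The empirical distribution of the gaps $T^2(s_{i+1}-s_i)$ converges to a probability measure that depends only on $\overline{Gx}$.*

All three follow from one statement. Let $\zeta$ be the Eskin–Masur cusp function (§2.1). Call a $U$-invariant probability measure $\nu$ on $M$ **$M$-tame** if

- $\sup_{t\in\mathbb R}\int\zeta\,d(g_t\nu)<\infty$, and
- the family $\{g_t\nu\}_{t\in\mathbb R}$ is tight in $M\setminus N$ for each affine invariant $N\subsetneq M$.

**Theorem D.** *The only $M$-tame measure is $\mu_M$.*

### Previous results

- Eskin, Mirzakhani and Mohammadi [EMM] proved B(1) and quadratic asymptotics with an additional Cesàro average, and conjectured that this average is unnecessary for counting. Forni [F2] proved B(1) outside a set of times of density zero and conjectured the full statement. Chaika and Khalil [CK] obtained Banach density zero.
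- The rank one conclusion of Theorem A was known for covers of Veech surfaces [EMWM], for eigenform loci in genus two [BSW], and for Rel dimension one and related spaces with marked points [CWY].
- For every $x$ and almost every $\theta$, Chaika and Lindsey [CL] proved that the horocycle orbit of $r_\theta x$ is dense in $M$.
- Gap distributions were known for almost every surface [AC, FS], and for special surfaces, notably Veech surfaces [UW, KSW].
- Solan has announced the convergence of circle averages; see [FS, §1.4]. I understand the announcement to cover B(1) and its counting application, and I claim no priority for those statements. I know of no written account, and the proof below does not use it.

To my knowledge Theorems A, B(2) and D are new. They concern horocycle measures and orbits before any push forward, about which B(1) gives no direct information. None of our results is effective.

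### Method

We smooth $\nu$ by Gaussian noise at scales $e^{-O(R)}$, measured in the Hodge metric. Because this metric is harmonic, the resulting entropy is subharmonic along Teichmüller discs up to an error $O(1/R)$. Its Laplacian is a squared commutator. Running backwards for a time of order $R^2$ makes this commutator *summable over the scales*. This forces the local dimension to take very few values and to change only finitely often. A closing lemma then excludes every value except full dimension, and the spectral gap finishes the proof.

The scheme "closing lemma, large dimension, spectral gap" follows Bourgain–Gamburd, Venkatesh and Lindenstrauss–Mohammadi–Wang [LMW]. For its last step in strata see Sanchez [Sa]. Our use of submodularity is close in spirit to Bénard–He [BH]. The Gaussian identities come from information theory [GSV] and from Eldan's stochastic localization [El]. In rank one we combine Ratner's shearing with a count in the spirit of Margulis–Tomanov [MT].

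## 2. Preliminaries

Implied constants may depend on fixed data, but never on the time $t$ or the large parameter $R$.

### 2.1 Recurrence

We use the following results.

**Classification** [EM, EMM]. There are countably many affine invariant submanifolds. Every ergodic probability measure for the upper triangular group is some $\mu_M$.

**Margulis functions** [EMM, Prop. 2.13]. For each affine invariant $N$, including $N=\emptyset$, there is an $SO(2)$-invariant function $f_N:\mathcal H\to[1,\infty]$ with these properties:

- It is infinite exactly on $N$ and locally bounded off $N$.
- Its sublevel sets have compact closure in $\mathcal H\setminus N$.
- $f_N(gx)\lesssim\|g\|^{C}f_N(x)$.
- There is $b$ such that, for each $c>0$ and all large $t$, the average of $f_N(g_tr_\theta x)$ over $\theta$ is at most $cf_N(x)+b$.

We put $\zeta=f_\emptyset$, which can be taken continuous [EMa, Ath].

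**Nondivergence** [MW]. There is a compact set in which every horocycle orbit without horizontal saddle connections asymptotically spends at least half of its time.

**Spectral gap** [AG]. The representation of $G$ on $L^2_0(\mu_M)$ has a spectral gap. Hence correlations of smooth compactly supported functions decay polynomially along $U$.

If $m=e^{2L}$ is an integer, the *$L$-walk* has independent steps $g_Lu_s$, with $s$ uniform in $m^{-1}\mathbb Z\cap[0,1)$. The product of $n$ steps is $g_{nL}u_s$, with $s$ uniform in $m^{-n}\mathbb Z\cap[0,1)$. Arc averages are bounded by a constant times circle averages. So, for large $L$ and a new $b$, one step satisfies $\mathbb Ef_N\le f_N/4+b$. Iterating gives
$$\int_0^1f_N(g_tu_sx)\,ds\le C_Ne^{-c_Nt}f_N(x)+C_N .\tag{2.1}$$
It also follows that some word of $O(\log\zeta(x))$ steps moves $x$ into a fixed compact set. We call this *transport to the compact part*.

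**Lemma 2.1.** *Let $\nu$ be $M$-tame and put $\nu_t=g_t\nu$.*

1. *The averages of $\nu_t$ over intervals whose lengths tend to infinity converge to $\mu_M$.*
2. *There are a compact set $\Omega$ and $c>0$ such that, outside a set of $\nu_t$-measure $O(e^{-ck})$, the segment $\{g_{-a}x\}_{0\le a\le k}$ spends time at least $ck$ in $\Omega$.*

*Proof.* Every limit in (1) is a probability measure, is invariant under the upper triangular group, and charges no proper $N$.

For (2), start the walk $y_j$ with law $\nu_{t-nL}$. Then $y_n$ has law $\nu_t$, and $y_j\in u_{[-1,0]}g_{(j-n)L}y_n$. Let $v$ be the number of $j<n$ with $\zeta(y_j)\le4b$. The drift inequality gives $\mathbb E[2^{n-v}(1+b)^{-v}]\le\mathbb E\zeta(y_0)=O(1)$. Apply Markov's inequality. ∎

### 2.2 The cocycle

For local arguments we replace $M$ by a finite manifold cover of its normalization. We lift measures evenly over the fibres and write $\mu$ for the lift of $\mu_M$. The limits in Lemma 2.1(1) are then bounded by a multiple of $\mu$, which is all we use.

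The cone over $M$ is modelled on $V\otimes\mathbb R^2$, where $V\subset H^1(S,\Sigma;\mathbb R)$. Let $p$ be the projection to absolute cohomology, and let $\Pi_x\subset V$ be the span of $\mathrm{Re}\,\omega_x$ and $\mathrm{Im}\,\omega_x$. The space $pV$ is symplectic [AEM], invariant under the Hodge star [Fi], and defined over a number field $\mathbf k$ [W]. Using the symplectic form, put
$$K=V\cap\ker p,\qquad H_x=\{v\in V:pv\perp p\Pi_x\},\qquad \bar H_x=pH_x .$$
Rank one means $\bar H=0$. **Through §7 we assume $\bar H\ne0$.**

The tangent space to $M$ is $T_x=\mathfrak{sl}_2\oplus(H_x\otimes\mathbb R^2)$. Its graded version is
$$E_x=E^0\oplus E^1\oplus E^2=\mathfrak{sl}_2\oplus(K\otimes\mathbb R^2)\oplus(\bar H_x\otimes\mathbb R^2),\qquad d_j=\dim E^j .$$
An element $g\in G$ induces maps $g_*$ on these spaces. It acts by $\mathrm{Ad}\,g$ on $\mathfrak{sl}_2$, by parallel transport on cohomology, and by $g$ on $\mathbb R^2$. These maps preserve volume on each block.

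On $E_x$ we use the Frobenius norm, a constant norm on $K$, and the Hodge norm on $\bar H$, all written $|\cdot|$. On $V\otimes\mathbb R^2$ we use the continuous norm $\|v\|=\sup_\gamma|v(\gamma)|/|\omega_x(\gamma)|$ of [AGY], where $\gamma$ runs over saddle connections. It defines the metric on $M$. Each of these norms is distorted by $g$ by a factor $O(\|g\|^2)$.

By [EFW, Thm. 1.2], the algebraic hull on $V$ is the full group that fixes $K$ pointwise and preserves $\Pi$ and the symplectic form:
$$SL(\Pi)\times\big(Sp(\bar H)\ltimes\mathrm{Hom}(\bar H,K)\big).\tag{2.2}$$

### 2.3 Harmonic metrics

Let $X_1=\mathrm{diag}(1,-1)$ and $X_2=\begin{pmatrix}0&1\\1&0\end{pmatrix}$. Write $X_iF(g)=\frac d{da}F(e^{aX_i}g)|_{a=0}$ and $\Delta=X_1^2+X_2^2$. On functions on $SO(2)\backslash G$, this is the Laplacian.

For a cocycle with inner products, put $Q(g)(v)=|g_*v|^2$. Call it *harmonic* if there are uniformly bounded operators $A_1,A_2$, self-adjoint for $Q$, and $J$, skew for $Q$, with
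$$X_iQ=2QA_i,\quad \Delta Q=4Q(A_1^2+A_2^2),\quad [J,A_1]=A_2,\quad [J,A_2]=-A_1.\tag{2.3}$$

The standard and adjoint representations are harmonic. So are $H^1$ and $\bar H$, by Forni's variational formulas [F1, FMZ]. In that case $Q$ is real analytic, $J=\pm\frac12*$, and $\|A_i\|\le1$. Moreover $\beta(x):=\|A_i|_{\bar H_x}\|$ is continuous and strictly less than $1$. Property (2.3) passes to direct sums, tensor products and exterior powers. Thus $E$ is harmonic, with block diagonal $A_i$.

For a self-adjoint operator $S$, put $\mathfrak c(S)=\sum_i|[S,A_i]|^2$, using the Hilbert–Schmidt norm. Since $\mathrm{Tr}(SA_2)=\mathrm{Tr}(J[A_1,S])$, and similarly for $A_1$,
$$|\mathrm{Tr}(SA_i)|^2\lesssim\mathfrak c(S).\tag{2.4}$$

Let $\mathcal S^0$ be the scalar operators on $E^0$, and let $\mathcal S^2=\mathrm{Sym}(\bar H)\otimes1$. Write $S^\perp$ for the component of $S$ orthogonal to $\mathcal S^j$.

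**Lemma 2.2.** *Let $j\in\{0,2\}$.*

1. *On $E^j$ we have $|S^\perp|^2\lesssim\mathfrak c(S)$, uniformly over compact subsets of $M$.*
2. *A symmetric 3-tensor on $E^j$ all of whose slices lie in $\mathcal S^j$ is zero.*
3. *For $\mu$-a.e. $x$, an operator on $\bar H_x$ that is self-adjoint for every $Q(g)$ is scalar.*

*Proof.* (1) The operators $\mathrm{ad}X_i$ act absolutely irreducibly on $E^0$. On $E^2$, the bound $\beta<1$ gives $\mathrm{sign}(A_i)=1\otimes X_i$. An operator commuting with both $1\otimes X_i$ lies in $\mathrm{End}(\bar H)\otimes1$. The gap $1-\beta$ makes this quantitative.

(2) Write $E^j=W\otimes\mathbb R^k$ with $k\ge2$, where $W=\mathbb R$ if $j=0$. By symmetry, all components with two different $\mathbb R^k$-indices vanish. The components with indices $(a,a,a)$ equal those with indices $(a,b,b)$, so they vanish too.

(3) These operators form a measurable invariant subbundle of $\mathrm{End}(\bar H)$, with invariant positive definite form $\mathrm{Tr}\,S^2$. By (2.2), the noncompact simple group $Sp(\bar H)$ acts on it through a compact group, and therefore trivially. Apply Schur's lemma. ∎

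### 2.4 Charts and boxes

For small $(X,v)\in T_x$, let $\exp_x(X,v)=e^X[x+v]$, where the brackets denote rescaling to area one. These charts are equivariant: $g\exp_x=\exp_{gx}g_*$.

For $y=\exp_x(X,v)$, the coordinate $v$ depends only on $\Pi_y$, the coordinate $pv$ only on $p\Pi_y$, and $X$ only on the absolute periods of $y$. So changes of centre have the triangular form
$$X'=X'(X,pv),\qquad v'=v'(v),\qquad pv'=(pv')(pv).\tag{2.5}$$

Suppose $\zeta(x)\le R^{10}$. Transport to the compact part gives the following.

- The map $\exp_x$ is a chart on a ball of radius $R^{-O(1)}$.
- There is a splitting $H_x\cong K\oplus\bar H_x$ that identifies $T_x$ with $E_x$ with distortion $R^{O(1)}$. We fix such splittings measurably.
- Let $\delta$ be exponentially small in $R$, and change the centre by at most $\delta$. On the $\delta$-ball, the derivative of (2.5) and its inverse have size $R^{O(1)}$. Its three diagonal blocks are within $R^{O(1)}\delta$ of fixed isometries.

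For the last assertion one also needs to compare Hodge norms. Nearby surfaces in the compact part are related by a piecewise affine map close to the identity. After transporting back, this map is $(1+R^{O(1)}\delta)$-quasiconformal, which gives the comparison.

For $r=(r_0,r_1,r_2)$ in the cone $\mathcal C=\{0<r_0\le r_2,\ 0<r_1\le r_2\}$, define the *box*
$$\Lambda_x(r)=\{(X,v):|X|\le e^{-r_0R},\ \|v\|\le e^{-r_1R},\ |pv|\le e^{-r_2R}\}.$$
When $\zeta(x)\le R^{10}$, its volume is $e^{-R\,d\cdot r}$ up to a factor $R^{O(1)}$. By (2.5), a change of centre as above distorts boxes by a factor $R^{O(1)}$, and by a bounded factor over a compact set.

### 2.5 Two covering facts

Let $x$ have law $\lambda$ on $\mathbb R^n$. For a symmetric convex body $\Lambda$, put $\mathfrak d(\Lambda)=\log\big(\lambda(x+\Lambda)/\mathrm{vol}\,\Lambda\big)$. The following hold up to random additive errors that are tight, uniformly in $\lambda,\Lambda,\Lambda'$:
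$$\mathfrak d(\Lambda)\le\mathfrak d(\Lambda')\quad\text{if }\Lambda'\subset\Lambda,\tag{2.6}$$
$$\mathfrak d(\Lambda)+\mathfrak d(\Lambda')\le\mathfrak d(\Lambda\cap\Lambda')+\mathfrak d(\Lambda+\Lambda').\tag{2.7}$$

For (2.6), cover $\Lambda$ by translates of $\Lambda'/2$ and use Fubini. This gives
$$\mathbb E\big[\lambda(x+\Lambda)/\lambda(x+\Lambda')\big]\lesssim\mathrm{vol}\,\Lambda/\mathrm{vol}\,\Lambda'.$$
In particular, dilating a body by $T$ changes $\mathfrak d$ by $O(|\log T|)$, up to a tight error.

For (2.7), John's theorem and simultaneous diagonalization reduce the claim to coordinate boxes with dyadic sides. By the same covering argument, we may replace centred boxes by the dyadic cells $B,B'$ and $B''\supset B\cup B'$ containing $x$. The ratio $\lambda(B)\lambda(B')/\big(\lambda(B\cap B')\lambda(B'')\big)$ has expectation at most $1$.

## 3. Gaussian information

Let $\xi$ have a compactly supported law $\eta$ on $E$, and let $Q$ be a positive definite form. Observe $Y=\xi+N$, where $N$ is an independent standard Gaussian for $Q$. In $Q$-orthonormal coordinates put
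$$\mathsf e=\xi-\mathbb E[\xi|Y],\qquad C=\mathrm{Cov}(\xi|Y),\qquad \mathsf i=-\log\int e^{\langle N,y-\xi\rangle-|y-\xi|^2/2}\,d\eta(y).$$
Let $f_\eta(x,Q)=\mathbb E[\mathsf i\,|\,\xi=x]$, and let $I_\eta(Q)=\mathbb E\,\mathsf i$ be the mutual information. Since $\mathsf e=\mathbb E[N|Y]-N$, all moments of $\mathsf e$ and $C$ are bounded independently of $\eta$ and $Q$.

Along an increasing path $Q_a$, couple the observations by $d(Q_aY_a)=\dot Q\xi\,da+\dot Q^{1/2}dB_a$, with $B$ a Brownian motion. They generate a filtration $\mathcal F_a$, for which $Y_a$ is a sufficient statistic. Let $\Sigma$ and $\kappa$ be the second and third central moments of the posterior law, in fixed coordinates. Itô's formula gives the standard filtering identities
$$d\mathsf i=\tfrac12\dot Q(\mathsf e)\,da+\langle\dot Q^{1/2}\mathsf e,dB\rangle,\qquad d\Sigma=-\Sigma\dot Q\Sigma\,da+\kappa(\dot Q^{1/2}dW),\tag{3.1}$$
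where $W$ is the innovation Brownian motion. Take expectations and use linearity in $\dot Q$. For variations of arbitrary sign this gives
$$\dot f_\eta=\tfrac12\mathbb E[\dot Q(\mathsf e)\,|\,\xi=x],\qquad (\mathbb E\Sigma)^{\textstyle\cdot}=-\mathbb E[\Sigma\dot Q\Sigma].\tag{3.2}$$

Now take $Q_\rho(g)=\bigoplus_je^{2\rho_j}Q(g)|_{E^j}$. Write $\partial_j=\partial/\partial\rho_j$ and $\partial=\sum_j\partial_j$. By (3.2),
$$\partial_jI=\mathbb E\,\mathrm{Tr}\,C_{jj},\qquad\partial_i\partial_jI=-2\mathbb E|C_{ij}|^2\ \ (i\ne j),\qquad\partial\,\mathbb EC=2\mathbb E(C-C^2).\tag{3.3}$$
By (2.3) and (3.2),
$$X_iI=\mathbb E\,\mathrm{Tr}(CA_i),\qquad \Delta I=2\sum_i\mathbb E\,\mathrm{Tr}(CA_i^2-CA_iCA_i).$$
Since $|[C,A]|^2=2\,\mathrm{Tr}(C^2A^2-CACA)$, we obtain the main identity
$$\boxed{\ \Delta I=\mathbb E\,\mathfrak c(C)+\partial\,\mathbb E\,\mathrm{Tr}\big(C(A_1^2+A_2^2)\big).\ }\tag{3.4}$$

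We also need a law of large numbers. Let some of the $\rho_j$ increase at unit speed in $a$, with the others fixed. Let $A$ be a bounded self-adjoint block diagonal operator supported on the moving blocks. Put $Z(a)=\langle A\mathsf e,\mathsf e\rangle-\mathrm{Tr}(AC)$.

Then $\mathbb E[Z(a')|\mathcal F_{a'}]=0$. For $a<a'$, replacing $\xi$ by $\mathbb E[\xi|\mathcal F_{a'}]$ makes $Z(a)$ measurable for $\mathcal F_{a'}$, and changes it by $O(e^{a-a'})$ in $L^2$. Hence $|\mathbb EZ(a)Z(a')|\lesssim e^{-|a-a'|}$. So for deterministic $\chi$,
$$\Big\|\int\chi(a)Z(a)\,da\Big\|_2\lesssim\|\chi\|_{L^2}.\tag{3.5}$$

## 4. Almost monotonicity

Fix an $M$-tame measure $\nu$, and put $\nu_t=g_t\nu$.

### 4.1 Local models

Given a compact set $\mathcal P\subset\mathcal C$, choose $\epsilon>0$ with $10\epsilon<\min(r_0,r_1)$ on $\mathcal P$. If $\mathcal P$ lies in the interior of $\mathcal C$, require also $10\epsilon<r_2-\max(r_0,r_1)$.

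Call $g=hg_au_s$ *admissible* if $h$ lies in a fixed compact set, $|s|\le1$ and $|a|\le\epsilon R/3$. Then $\int\zeta\,d(g\nu_t)=O(1)$. Sets of measure $O(R^{-10})$ are called *negligible*.

Outside a negligible set, we partition $(M,\nu_t)$ into $e^{O(R)}$ *cells* of diameter at most $e^{-2\epsilon R}$. We do this so that, off a negligible set, the cell $B$ of $x$ contains the ball of radius $e^{-3\epsilon R}$ about $x$.

To construct the partition, cover $\{\zeta\le R^{10}\}$ by $R^{O(1)}$ translates of fixed charts, by elements of norm $R^{O(1)}$. In each fixed chart take a grid of mesh $e^{-2.3\epsilon R}$. Shift it so that the $e^{-2.7\epsilon R}$-neighbourhood of its walls has exponentially small mass. Assign each point to the first cube containing it.

In each cell $B$ choose a point $z=z_B$ at random, according to $\nu_t|_B$. Discard the cells with $\zeta(z)>R^{10}$. Let $\eta_B$ be the normalized measure $\nu_t|_B$, read in $T_z\cong E_z$. Averages over cells include the average over $z$. Put
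$$\Lambda^g(r)=g_*^{-1}\Lambda_{gz}(r).$$
Let $g$ be admissible and $r\in\mathcal P$. Apply §2.4 to the centres $gx$ and $gz$, which are at distance at most $e^{-\epsilon R}$. Off a negligible set, it shows that
$$g^{-1}\exp_{gx}\Lambda_{gx}(r)\ \text{ equals }\ x+\Lambda^g(r)\ \text{ in the chart at }z,\text{ up to dilation by }R^{O(1)}.\tag{4.1}$$

### 4.2 The entropy

Let $w$ be a smooth probability density whose support $\mathcal P$ is a compact subset of the interior of $\mathcal C$. Let $\mathbf v\in E_x$ be $\exp_x^{-1}y$ with its $j$-th block multiplied by $e^{r_jR}$. For a probability measure $\lambda$ on $M$, and $\zeta(x)\le R^{10}$, define
$$F_\lambda(x)=-\int w(r)\,\mathbb E_N\log\int_{|\mathbf v|\le R}e^{\langle N,\mathbf v\rangle-|\mathbf v|^2/2}\,d\lambda(y)\,dr,$$
$$D_R(\lambda,x;r)=d\cdot r+R^{-1}\log\lambda\big(\exp_x\Lambda_x(r)\big).$$
Set both to zero when $\zeta(x)>R^{10}$. The number $D_R$ measures the deficit from full dimension. The model version of $F$ is
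$$F_B(x,g)=\int w(r)f_{\eta_B}\big(x,Q_{Rr}(g)\big)\,dr .$$

**Lemma 4.1.** *For admissible $g$,*
$$F_{g\nu_t}(gx)=F_B(x,g)-\log\nu_t(B)+O(R^{-2})\quad\text{in }L^1(\nu_t).\tag{4.2}$$
*Moreover,*
$$F_{\nu_t}(x)=R\int w(r)\big(d\cdot r-D_R(\nu_t,x;r)\big)\,dr+o(R)\quad\text{in }L^1(\nu_t).\tag{4.3}$$
*For bounded $g$ and $r\in\mathcal P$, the information $\mathsf i$ at $Q_{Rr}(g)$ satisfies $\mathsf i-\log\nu_t(B)=R(d\cdot r-D_R)+o(R)$ in probability.*

*Proof.* Each Gaussian integral is at most $e^{|N|^2/2}$, and at least $e^{-|N|-1}$ times the mass of the unit ball. The relevant part of $M$ is covered by $e^{O(R)}$ balls of half that size. Hence all the terms in (4.2) have $L^2$ norm $O(R)$, and negligible sets contribute $O(R^{-4})$.

We may therefore assume that the unit ball has mass at least $e^{-CR}$ and that $|N|\le R^{2/3}$. The integrand is then at most $e^{-R^2/10}$ for $|\mathbf v|\ge R/2$. So neither the truncation nor the restriction to a cell matters.

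Now compare the chart at $gx$ with the chart at $gz$, giving the latter the splitting transported from $z$. The off-diagonal blocks of the derivative of the change of chart go from $E^2$ to $E^0\oplus E^1$, and have size at most $e^{3\epsilon R}$. Rescaling multiplies them by at most $e^{-10\epsilon R}$. Thus, on the ball of radius $R$, the two rescaled displacement vectors differ by an isometry and an exponentially small error. This proves (4.2).

The same bounds place the Gaussian integral between the masses of two boxes that differ by a dilation $R^{O(1)}$, up to factors $e^{O(1+|N|^2)}$. The remaining assertions follow from (2.6) and the $L^2$ bound. ∎

Put $\phi(t)=\int F_{\nu_t}\,d\nu_t$. Fix a smooth compactly supported probability density $\psi$ on $G$. Using the cells of $\nu_t$, define for $|a|\le\epsilon R/3$
$$\mathcal E(t,a)=\sum_B\nu_t(B)\iint w(r)\psi(h)\,\mathbb E\,\mathfrak c(C)\,dh\,dr,$$
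where $C$ is computed for $\eta_B$ and $Q_{Rr}(hg_a)$.

**Proposition 4.2.** *For $t'\le t$,*
$$\phi(t)\ge\phi(t')-O\big(1+(t-t')/R\big).\tag{4.4}$$
*For each fixed $\tau>0$, uniformly in $a$,*
$$\frac1{\tau R^2}\int_{-\tau R^2}^0\mathcal E(t,a)\,dt=O_\tau(1/R).\tag{4.5}$$

*Proof.* We have $|\phi|\lesssim R$. Since $X_iI$ is bounded, (4.2) shows that $\phi$ has bounded oscillation on unit intervals.

Write $h=kg_{b(h)}u$ with $k\in SO(2)$ and $u\in U$. Then $hg_a\nu_t=k\nu_{t+a+b(h)}$. Our metrics are rotation invariant, so (4.2) gives
$$\phi(t+a+b(h))=\mathrm{const}+\sum_B\nu_t(B)\int w(r)I_{\eta_B}\big(Q_{Rr}(hg_a)\big)\,dr+O(R^{-2}),$$
where the constant is independent of $h$.

Integrate this against $\Delta\psi$ and apply (3.4). The last term of (3.4) contributes $O(1/R)$, by integration by parts in $r$. On functions of $b(h)$, the Laplacian is $\partial_b^2+2\partial_b$. Therefore, with $\bar\phi(t)=\int\phi(t+b(h))\psi(h)\,dh$,
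$$\mathcal E(t,a)=(\bar\phi''+2\bar\phi')(t+a)+O(1/R).$$
Here $\bar\phi-\phi$ and $\bar\phi'$ are bounded, and $\mathcal E\ge0$. Integrating in $t$ proves both claims. ∎

## 5. The dimension profile

Fix $\tau>0$. Choose $t$ uniformly in $[-\tau R^2,0]$, and then choose $x$ with law $\nu_t$. Write $D_R(r)=D_R(\nu_t,x;r)$. By Lemma 2.1, all limit laws of $x$, and of the centre $z$ of its cell, are bounded by a multiple of $\mu$.

Pass to a subsequence of $R\to\infty$ along which the values $D_R(r)$ at rational $r$ converge jointly in law. By (2.6), (2.7) and monotonicity of measure, the limit extends to a random Lipschitz function $D$ on $\mathcal C$ with
$$0\le D\le d\cdot r,\qquad0\le\partial D/\partial r_j\le d_j,\qquad D(r)+D(r')\le D(r\vee r')+D(r\wedge r').\tag{5.1}$$
Since $D_R-d\cdot r$ is monotone, the convergence in law holds in the locally uniform topology on the interior. **Our goal is to prove that $D=0$ almost surely.**

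**Lemma 5.1 (stationarity).** *Fix $\ell>0$ and $r\in\mathcal C$, and let $g=g_{\ell R}u_s$ with $|s|\le1$. Then $D_R(g\nu_t,gx;r)-D_R(r)\to0$ in probability.*

*Proof.* By (3.2),
$$X_iF_B(x,g)=\int w(r)\,\mathbb E[\langle A_i\mathsf e,\mathsf e\rangle\,|\,\xi=x]\,dr.$$
Apply (3.5) on lines parallel to $(1,1,1)$, and then (2.4). The mean of $|X_iF_B(x,hg_a)|$ over $x$ and $h$ is then $O(R^{-1/2}+\mathcal E(t,a)^{1/2})$.

Suppose $\ell\le\epsilon/3$. Integrate along the curve $a\mapsto hg_a$ and use (4.5). This gives $F_B(x,hg_{\ell R})-F_B(x,h)=O(R^{1/2})$ in $L^1$. Removing the bounded element $h$ costs $O(1)$ in $L^1$. By (4.2),
$$F_{\nu_{t+\ell R}}(g_{\ell R}x)-F_{\nu_t}(x)=o(R)\quad\text{in probability}.$$

A time shift of size $O(R)$ changes the law of $(t,x)$ by $o(1)$ in total variation. So the last conclusion extends to every fixed $\ell$ by iteration. Now use (4.3) with $w$ supported arbitrarily near $r$, together with the Lipschitz bound. This proves the case $s=0$.

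Finally, $u_s$ preserves $\nu_t$ and distorts boxes by a bounded factor. ∎

**Lemma 5.2 (two phases).** *Choose $r$ and $h$ with densities $w$ and $\psi$, and compute $C$ for $\eta_B$ and $Q_{Rr}(h)$. For $j\in\{0,2\}$, the distance from $C_{jj}$ to $\{0,\mathrm{Id}\}$ tends to zero in probability.*

*Proof.* By (4.5), $\mathfrak c(C)\to0$ in probability. By (3.3) and integration by parts, $C_{ij}\to0$ in probability for $i\ne j$. Both facts persist if $Rr$ is shifted by a fixed vector $(a,a,a)$.

Let $\pi$ be the centred posterior law, with its $j$-th block dilated by $e^{r_jR}$. Its moments are bounded in mean. So we may pass to a limit in law of $(z,h,\pi)$.

Suppose $e^{2a}Q(h')>Q(h)$. The posterior for the parameters $(h',Rr+(a,a,a))$ is obtained from $\pi$ by one more Gaussian observation, of precision $q=e^{2a}Q(h')-Q(h)$. This operation is continuous in $\pi$. Its possible outcomes are the exponential tilts of $e^{-q/2}\pi$.

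Fix a large $a$. In the limit, almost surely and for $\psi$-a.e. $h'$, every such tilt has a covariance that is block diagonal and commutes with $A_1(h')$ and $A_2(h')$. These covariances are the Hessians of the logarithmic Laplace transform of $e^{-q/2}\pi$. Hence $\pi$ is a product over the three blocks. By Lemma 2.2(1) and (2), the third derivative of that transform vanishes on $E^j$. So the $j$-th factor of $\pi$ is Gaussian, supported on some subspace $W\subset E^j$.

Now take $h'=h$ and any $a>0$. The extra observation changes an eigenvalue $c$ of $C_{jj}$ to
$$\frac{e^{2a}c}{1+(e^{2a}-1)c}.$$
It leaves the limiting law of the eigenvalues unchanged. Letting $a\to\infty$ gives $c\in\{0,1\}$. So the $j$-th factor of $\pi$ is the standard Gaussian of $Q(h)|_W$.

It follows that the normalized covariance at $h'$ is the $Q(h')$-orthogonal projection $P(h')$ onto $W$. It commutes with the $A_i(h')$ for $h'$ in an open set, and hence on all of $G$ by analyticity. By (2.3), the orthogonal complement of $W$ is then independent of $h'$, and so is $P(h')$. By Lemma 2.2(1) and (3), this projection is scalar. ∎

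The next step uses the rate $1/R$ in (4.5). Convergence to zero alone would not suffice.

**Proposition 5.3.** *Let $j\in\{0,2\}$. Almost surely, on almost every line parallel to the $r_j$-axis, $D$ is piecewise affine in the interior of $\mathcal C$, with locally finitely many pieces and with slopes in $\{0,d_j\}$.*

*Proof.* Work in a coordinate box on which $w$ is bounded below. Choose $h$ and the line at random. Restrict to the event that $z$ lies in a given compact set, whose probability can be made arbitrarily close to one.

Increase $\rho=Rr_j$ along the line, and write $C$ for $C_{jj}$. By (3.1),
$$dC=2(C-C^2)\,d\rho+\sum_k\kappa_k\,dW_k,$$
where the $\kappa_k$ are the slices of a symmetric 3-tensor $\kappa$. By (4.5) and Lemma 2.2(1),
$$\mathbb E\int|C^\perp|^2\,d\rho=O(1).\tag{5.2}$$

Put $\theta=1+\mathrm{Tr}\,C$ and $\Psi(C)=|C^\perp|^2/\theta$. The space $\mathcal S^j$ is closed under squaring, so $|(C^2)^\perp|\lesssim|C||C^\perp|$. Hence $|d\Psi(C-C^2)|\lesssim|C^\perp|^2$. Also
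$$\sum_kd^2\Psi(\kappa_k,\kappa_k)=\frac2\theta\sum_k\Big|\kappa_k^\perp-\frac{\mathrm{Tr}\,\kappa_k}\theta C^\perp\Big|^2\ge0 .$$
By Lemma 2.2(2), this sum is $\gtrsim|\kappa|^2$ on a small neighbourhood $\mathcal O$ of $\mathrm{Id}$. Itô's formula, (5.2) and the moment bounds at the endpoints give
$$\mathbb E\int|\kappa|^2\,1_{\mathcal O}(C)\,d\rho=O(1).\tag{5.3}$$

Let $\chi(C)=\chi_0(|C-\mathrm{Id}|^2)$ be a smooth cutoff, supported in $\mathcal O$ and equal to $1$ near $\mathrm{Id}$, with $\chi_0'\le0$. Then
$$d\chi(C-C^2)=-2\chi_0'\,\mathrm{Tr}\big(C(C-\mathrm{Id})^2\big)\ge0 .$$
By (5.3), the bounded process $\chi(C)$ is therefore the sum of an increasing process, a martingale of bounded variance, and a process of bounded expected variation. Its expected number of crossings of $[1/3,2/3]$ is consequently $O(1)$.

Combine this with Lemma 5.2. In probability, $\mathrm{Tr}\,C$ is within $o(R)$ in $L^1(d\rho)$ of a $\{0,d_j\}$-valued step function whose number of jumps is tight. By (3.1) and (3.5), the increments of $\mathsf i$ equal those of $\int\mathrm{Tr}\,C\,d\rho$, up to $O(R^{1/2})$ in $L^2$. The last assertion of Lemma 4.1 transfers this to $d\cdot r-D$. Finally, the functions with a bounded number of pieces and these two slopes form a closed set. ∎

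A box with parameter $r_0$ contains $\gtrsim e^{\ell R}$ disjoint $U$-translates of the box with parameter $r_0+\ell$. Thus $U$-invariance gives $\partial D/\partial r_0\le2<d_0$. By Proposition 5.3,
$$D\text{ does not depend on }r_0.\tag{5.4}$$
From now on we write $D(a,b)$, with $(a,b)=(r_1,r_2)$.

## 6. A closing lemma

**Proposition 6.1.** *Almost surely, $d_2b-D(1,b)\to\infty$ as $b\to\infty$.*

We show that failure would put many points very close to algebraic planes of small height. We first show that this is rare.

### 6.1 Algebraic planes are rarely approached

An *algebraic plane* is a 2-plane $P\subset pV$ defined over a real number field $F$ of degree at most $[\mathbf k:\mathbb Q]\dim H^1$. Let $\xi\in\bigwedge^2H^1(S;F)$ be a Plücker vector for $P$, and let $\mathfrak a$ be the fractional ideal generated by its coordinates in an integral basis. Using Hodge norms, define the Weil height
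$$\mathrm{ht}_x(P)=\frac1{[F:\mathbb Q]}\Big(\sum_{\sigma:F\to\mathbb C}\log|\sigma\xi|_x-\log\mathrm N\mathfrak a\Big).$$

If $P$ is spanned by the two components of $p\omega_x+v$, with $v\in\bar H_x\otimes\mathbb R^2$, put $\delta_x(P)=|v|$. Otherwise put $\delta_x(P)=\infty$.

We move planes along $G$-orbits by parallel transport, so that $v$ transforms by $g_*$. Both $\mathrm{ht}$ and $\log\delta$ change by $O(\log\|g\|)$. We need three further facts.

*Finiteness.* By Northcott's theorem, a relatively compact chart carries only finitely many algebraic planes of bounded height.

*Separation.* There is $A\ge2$ with the following property. If $q$ is large and $\zeta(x)\le e^{2q}$, then at most one algebraic plane has $\mathrm{ht}_x\le2q$ and $\delta_x\le e^{-Aq/2}$. This is Liouville's inequality, after transport to the compact part.

*Heights rarely drop.* There is $\alpha>0$ such that, for all $y$, $P$ and $k,m\ge0$,
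$$\mathrm{Leb}\{s\in[0,1]:\mathrm{ht}_{g_ku_sy}(P)\le\mathrm{ht}_y(P)-m\}\lesssim e^{-\alpha m}.\tag{6.1}$$
To prove this, let $S$ be the orthogonal projection onto the real line through $\sigma\xi$. By (2.3), $X_i\log|\sigma\xi|=\mathrm{Tr}(SA_i)$ and $\Delta\log|\sigma\xi|=\mathfrak c(S)$. By (2.4), $|\nabla\mathrm{ht}|^2\lesssim\Delta\,\mathrm{ht}$. So $e^{-\alpha\,\mathrm{ht}}$ is superharmonic for small $\alpha$. Compare arcs with circles and apply Markov's inequality.

Parallel transport on $\bar H$ along a geodesic distorts norms by at most $\exp\int\beta$. By Lemma 2.1(2), there is $c\in(0,1/2)$ such that
$$\int_0^k\beta(g_{-a}x)\,da\le(1-c)k\quad\text{outside a set of }\nu_t\text{-measure }O(e^{-ck}).\tag{6.2}$$

**Lemma 6.2.** *Uniformly in $t$, as $q\to\infty$,*
$$\nu_t\{x:\text{some algebraic }P\text{ has }\mathrm{ht}_x(P)\le q/2\text{ and }\delta_x(P)\le e^{-2Aq}\}\to0 .$$

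*Proof.* Put $x_k=g_{-k}x$ and $q_k=q+ck/(2A)$. Outside a set of measure $o(1)$, for all integers $k\ge0$,
$$\zeta(x_k)\le e^{q_k},\qquad\int_0^k\beta(x_a)\,da\le(1-c)k+q .$$
Given such an $x$ and a plane $P$ as in the statement, consider the conditions
$$\mathrm{ht}_{x_k}(P)\le q_k,\qquad\delta_{x_k}(P)\le e^{-Aq_k}.\tag{6.3}$$

Suppose that they first fail at the integer $k\ge1$. Sample $x$ as $g_ku_sy$, where $y$ has law $\nu_{t-k}$ and $s$ is uniform in $[0,1]$. At $y$, the bounds (6.3) hold up to bounded errors in $\mathrm{ht}$ and $\log\delta$. By separation, $P$ is determined by $y$ and does not depend on $s$.

If the height condition fails, (6.1) bounds the probability in $s$ by $O(e^{-\alpha(q_k-q/2)})$.

If the distance condition fails, the vector $v=(v_1,v_2)$ of $P$ at $y$ has $|v|\gtrsim e^{-Aq_k}$. On the other hand, the bound on $\delta_x(P)$ gives
$$e^k|v_1+sv_2|_y\lesssim e^{(1-c)k+q}e^{-2Aq}.$$
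Thus $|v_1+sv_2|\lesssim e^{-ck/2-(A-1)q}|v|$. This has probability $O(e^{-ck/2-(A-1)q})$ in $s$.

The sum of these probabilities over $k$ tends to zero as $q\to\infty$.

It remains to treat the points for which (6.3) never fails. For each real $k\geq 0$, the plane is again determined by $y$. By (6.1), outside a set of measure $o(1)$ uniformly in $k$, the point $x_k$ lies in
$$\{y:\zeta(y)\le e^q,\ \text{and some }P\text{ has }\mathrm{ht}_y(P)\le q,\ \delta_y(P)\le Ce^{-Aq_k}\}.$$
By finiteness, these sets are compact. As $k\to\infty$ they decrease to a set on which $p\Pi_y$ takes locally finitely many values. That set is $\mu$-null, because $\bar H\ne0$. By Lemma 2.1(1), the lower limit of their $\nu_{t-k}$-measures is zero. ∎

### 6.2 Proof of Proposition 6.1

The function $d_2b-D(1,b)$ is nondecreasing. Suppose that it is bounded with positive probability. Write $\mathsf B_x(r_0)=\exp_x\Lambda_x(r_0,1,n)$, where $n$ is a large integer to be chosen last.

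There are $h,\delta>0$ and a compact set $\Omega$, all independent of $n$, with the following property. Fix $L_0$ with $4cL_0>2h+7$, and put $L=L_0R$. For large $R$ in our subsequence there is a time $t$ at which the set $\mathcal G$ of points $x\in\Omega$ satisfying
$$\nu_t(\mathsf B_x(3))\ge e^{-hR},\qquad\nu_t(\mathsf B_x(2))\le e^{-5R/2}\nu_t(\mathsf B_x(1)),\qquad\int_0^L\beta(g_{-a}x)\,da\le(1-c)L$$
has $\nu_t$-measure at least $\delta$. The second condition comes from (5.4), and the third from (6.2).

*Step 1: returns.* Cover $\mathcal G$ by $O(e^{hR})$ boxes $\mathsf B_x(3)$, centred in $\mathcal G$ and with bounded overlap. Put $s_0=e^{2L-(h+1)R}$. In one box, consider the points of $\mathcal G$ that do not return to the intersection of $\mathcal G$ with that box at any horocycle time in $[s_0,e^{2L}]$. This set has $e^{(h+1)R}$ disjoint $U$-translates. So the set $\mathcal G'$ of returning points satisfies $\nu_t(\mathcal G\setminus\mathcal G')=O(e^{-R})$.

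*Step 2: transverse pairs.* Call $x\in\mathcal G'$ *bad* if every point $\exp_x(X,v)\in\mathcal G'\cap\mathsf B_x(1)$ has lower left entry $|X_{21}|<e^{-2R}$. For bad $x$, the set $\mathcal G'\cap\mathsf B_x(1)$ is covered by $O(e^{2R})$ boxes $\mathsf B_y(2)$ centred in it. Its mass is therefore $O(e^{-R/2})$ times the mass of a bounded dilate of $\mathsf B_x(1)$. A cover with bounded overlap shows that the bad points have total mass $O(e^{-R/2})$.

So for $x$ in a set of measure at least $\delta/2$, we find four nearby points $x$, $x'$, $y=u_sx$ and $y'=u_{s'}x'$ in $\mathcal G$, with $s,s'\in[s_0,e^{2L}]$. Up to errors $O(e^{-nR})$, their absolute periods satisfy
$$p\omega_{x'}=e^Xp\omega_x,\qquad p\omega_y=e^Yp\omega_x,\qquad p\omega_{y'}=e^{Y'}p\omega_{x'},$$
where $|X|\le e^{-R}$, $|X_{21}|\ge e^{-2R}$ and $|Y|,|Y'|\lesssim e^{-3R}$.

*Step 3: an algebraic plane.* Trivialize cohomology in one of finitely many charts covering $\Omega$. Parallel transport along the two horocycle segments gives integral symplectic matrices $\gamma$ and $\gamma'$, of size $e^{O(L)}$, which preserve $pV$. Up to errors $e^{O(L)-nR}$, both preserve the splitting $pV=p\Pi_x\oplus\bar H_x$.

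We have $u_s=g_Lu_{se^{-2L}}g_{-L}$, and all four endpoints lie in $\mathcal G$. Hence the $\bar H_x$-blocks of $(\gamma\gamma')^{\pm1}$ have norm $O(e^{4(1-c)L})$. Up to the same errors, the $p\Pi_x$-block of $\gamma\gamma'$ has determinant one and trace
$$\mathrm{tr}\big(u_{-s}e^Ye^{-X}u_{-s'}e^{Y'}e^X\big)=ss'\,(e^Ye^{-X})_{21}(e^{Y'}e^X)_{21}+O(e^{2L}).$$
Its modulus is $\gtrsim e^{4L-(2h+6)R}$. By the choice of $L_0$, this exceeds the norm of the $\bar H_x$-blocks by a factor $\gtrsim e^R$.

Put $\Theta=\gamma\gamma'+(\gamma\gamma')^{-1}$. On $pV$, this operator is within $e^{O(L)-nR}$ of one that is a large scalar on $p\Pi_x$ and is much smaller on $\bar H_x$. For large $n$, it therefore has a two-dimensional spectral subspace $P$ with $\delta_x(P)\le e^{O(L)-nR}$.

The plane $P$ is symplectic, and $\Theta$ is self-adjoint for the symplectic form. So $\Theta$ acts on $P$ by a scalar $\vartheta$, and $P=pV\cap\ker(\Theta-\vartheta)$. The matrix $\Theta$ is integral and of size $e^{O(L)}$. Thus $P$ is an algebraic plane defined over $\mathbf k(\vartheta)$, and Cramer's rule gives $\mathrm{ht}_x(P)=O(L)$.

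The constants in $O(L)$ do not depend on $n$. Take $q=C_1R$ with $C_1$ large, and then take $n$ large. This contradicts Lemma 6.2. ∎

## 7. Proof of Theorem D in rank at least two

### 7.1 Expansion in every direction

Let $\mathbb B_x$ be the unit ball of $H_x\otimes\mathbb R^2$.

**Lemma 7.1.** *There are $\sigma,p_0>0$ and $n\in\mathbb N$ with the following property. Fix $\ell>0$ and put $L=\ell R$. With probability tending to one in $x$, the inclusion*
$$\sum_{i=1}^n(g_Lu_{s_i})_*^{-1}\mathbb B_{g_Lu_{s_i}x}\supset e^{(1+\sigma)L}\mathbb B_x$$
*holds for a set of $(s_1,\dots,s_n)\in[0,1]^n$ of measure at least $p_0$.*

*Proof.* Let $\lambda$ be the top Lyapunov exponent of $\bar H$ for $\mu$. If $\lambda=0$, the Kontsevich–Forni formula [FMZ] would make the Hodge norm on $\bar H$ invariant, contradicting (2.2). So $\lambda>0$.

The top exponent of $(H\otimes\mathbb R^2)^*$ is $1+\lambda$, and it is attained on $(\bar H\otimes\mathbb R^2)^*$. Call a covector *slow* if its forward exponent is smaller. Slow covectors form a subspace, and slowness is invariant under the lower triangular group.

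We first argue as Furstenberg and Kifer do. The covectors at $x$ that are slow at $gx$ for almost every $g$ form an invariant subbundle. By (2.2), every nonzero invariant subbundle contains $(\bar H\otimes\mathbb R^2)^*$, because that is the space of unipotent fixed vectors and it is irreducible. So our subbundle is zero.

Let $q(x)$ be the supremum, over $\xi\ne0$, of the Gaussian measure of $\{s:\xi\text{ is slow at }u_sx\}$. The supremum is attained, by upper semicontinuity. Hence $q<1$ almost everywhere. If $s_0$ is a density point of one of these sets, then $q(g_tu_{s_0}x)\to1$ as $t\to\infty$. By Poincaré recurrence and Fubini, it follows that $q=0$ almost everywhere.

Let $m_{L_1}(x)=\inf_{\|\xi\|=1}\mathbb E\log\|g_*\xi\|$, where $g$ is one step of the $L_1$-walk. If $q(x)=0$, compactness shows that the measure of the set of $s$ for which $\xi$ is within angle $\delta$ of the slow space tends to zero with $\delta$, uniformly in $\xi$. Oseledets' theorem now gives $m_{L_1}/L_1\to1+\lambda$ almost everywhere.

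The functions $m_{L_1}/L_1$ are continuous and uniformly bounded. Start the $L_1$-walk at our random point $x$, and run it for $L/L_1$ steps. At every step, the limit laws are bounded by a fixed multiple of $\mu$. Sum the one-step bounds, apply Markov's inequality, and take $L_1$ large. With probability tending to one in $x$, we get
$$\int_0^1\log\|(g_Lu_s)_*\xi\|\,ds\ge(1+\lambda/2)L\quad\text{for all unit }\xi .$$
The integrand is at most $2L+O(1)$. So, with $\sigma=\lambda/8$, it exceeds $(1+2\sigma)L$ on a set of measure at least $\lambda/5$.

Now add the bodies one at a time. If the current sum does not contain $e^{(1+\sigma)L}\mathbb B_x$, some unit covector is at most $e^{(1+\sigma)L}$ on it. With probability at least $\lambda/5$, the next body then multiplies the volume by $\gtrsim e^{\sigma L}$. All the volumes lie between $e^{-CL}$ and $e^{CL}$, so a bounded number of successes suffices. ∎

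### 7.2 Two inequalities for the profile

**Lemma 7.2.** *Almost surely, the following hold for all small $\ell>0$. How small $\ell$ must be is locally uniform in the other parameters.*

*If $0<a\le b<b_+$ and $b_\ell=b-(1+\sigma)\ell$, then*
$$D(a-\ell,b)-D\big(\min(a-\ell,b_\ell),b_\ell\big)\le n\big(D(a,b_+)-D(a,b)\big).\tag{7.1}$$

*If $0<a<b_-<b<b_+$, then*
$$2D(a,b)\le D(a-\ell,b_+)+D(a+\ell,b_-)+d_2(b-b_-+\ell).\tag{7.2}$$

*Proof.* By continuity it suffices to treat rational parameters. Fix $0<r_0<a/2$, put $L=\ell R$, and work in the chart at the centre $z$ of the cell of $x$. For a convex body $\Lambda$, put
$$\mathsf D(\Lambda)=R^{-1}\log\big(\nu_t(x+\Lambda)/\mathrm{vol}\,\Lambda\big).$$
Below, inclusions hold up to dilation by $e^{o(R)}$, and inequalities hold up to $o(1)$ in probability. The bodies depend on $z$ but not on $x$, so (2.6) and (2.7) apply. By (4.1) and Lemma 5.1,
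$$\mathsf D(\Lambda^g(r))=D_R(r)$$
for all the elements $g$ that we use.

*Proof of (7.1).* For $g=g_Lu_{s_i}$, put $\Lambda_i=\Lambda^g(r_0,a,b)$ and $\Lambda_i^+=\Lambda^g(r_0,a,b_+)$. Put also $\Lambda_0=\Lambda_z(r_0-2\ell,a-\ell,b)$.

The map $g_*^{-1}$ expands $K\otimes\mathbb R^2$ by $O(e^L)$, and every vector by $O(e^{2L})$. Hence $\Lambda_i^+\subset\Lambda_0\cap\Lambda_i$. For every $\Lambda\supset\Lambda_0$, inequalities (2.7) and (2.6) give
$$\mathsf D(\Lambda)-\mathsf D(\Lambda+\Lambda_i)\le\mathsf D(\Lambda\cap\Lambda_i)-\mathsf D(\Lambda_i)\le\mathsf D(\Lambda_i^+)-\mathsf D(\Lambda_i).$$

Apply this $n$ times, adding $\Lambda_1,\dots,\Lambda_n$ to $\Lambda_0$. On the event of Lemma 7.1 for $z$, the sum $\Lambda_0+\dots+\Lambda_n$ contains $\Lambda_z(r_0-2\ell,\min(a-\ell,b_\ell),b_\ell)$. By (2.6), this gives (7.1) for $D_R$ on that event. The event has conditional probability at least $p_0$, and (7.1) does not involve the $s_i$. So (7.1) holds almost surely in the limit.

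*Proof of (7.2).* Take $\Lambda=\Lambda_z(r_0,a,b)$ and $\Lambda'=\Lambda^{g_{2L}}(r_0,a,b)$. Since $\ell$ is small compared with $b_--a$, all the boxes below are products of their components in $E^0$, $E^1$ and $E^2$.

The $E^1$-components of $\Lambda+\Lambda'$ and $\Lambda\cap\Lambda'$ have horizontal and vertical radii $e^{-aR}(1,e^{2L})$ and $e^{-aR}(e^{-2L},1)$. These are the $E^1$-components of $\Lambda^{g_L}$ with $r_1=a-\ell$ and $r_1=a+\ell$, respectively. In particular, $\Lambda+\Lambda'\supset\Lambda^{g_L}(r_0+6\ell,a-\ell,b_+)$. So in the limit $\mathsf D(\Lambda+\Lambda')$ is at most $D(a-\ell,b_+)$.

The singular values of $g_{2L}$ on $E^2$ are $e^{\pm2L}\varsigma_i$, where $e^{-2L}\le\varsigma_i\le e^{2L}$ and $\prod_i\varsigma_i=1$. The product of those exceeding $1$ is therefore $e^{d_2L}$. So the $E^2$-component of $\Lambda\cap\Lambda'$ has volume $e^{-d_2(b+\ell)R}$.

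Pass from $\Lambda\cap\Lambda'$ to $\Lambda^{g_L}(r_0+6\ell,a+\ell,b_-)$ in two steps. First shrink the $E^0$-component, which does not decrease $\mathsf D$. Then enlarge the $E^2$-component, which does not decrease the mass. So in the limit $\mathsf D(\Lambda\cap\Lambda')$ is at most $D(a+\ell,b_-)+d_2(b-b_-+\ell)$.

Now apply (2.7) to $\Lambda$ and $\Lambda'$. ∎

### 7.3 The profile vanishes

Fix a typical realization of $D$. Take $a$ such that Proposition 5.3 applies to $D(a,\cdot)$, and such that $D(\cdot,b)$ is differentiable at $a$ for all rational $b>a$. Almost every $a$ has these properties.

We claim that the slope of $D(a,\cdot)$ never drops from $d_2$ to $0$. Suppose that it does so at $b$. Choose rationals $b_-<b<b_+$ in the two adjacent pieces, and put $\alpha_\pm=\partial_aD(a,b_\pm)$. Then
$$D(a,b)=D(a,b_+)=D(a,b_-)+d_2(b-b_-).$$
So (7.2) gives $\alpha_+-\alpha_-\le d_2$.

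On the other hand, the last inequality in (5.1) gives $D(a-\ell,b_+)=D(a-\ell,b)$. By (7.1), this equals $D(a-\ell,b_\ell)$. Hence
$$D(a-\ell,b_+)\le D(a-\ell,b_-)+d_2(b-b_-)-(1+\sigma)d_2\ell .$$
This gives $\alpha_+-\alpha_-\ge(1+\sigma)d_2$, a contradiction. The claim follows.

So if the slope $d_2$ occurs at all, it persists as $b\to\infty$. Then $d_2b-D(a,b)$ is bounded. Since $D$ is Lipschitz in $a$, this contradicts Proposition 6.1. Hence $D(a,b)=D(a,a)$ for all $b\ge a$, first for almost every $a$ and then for every $a$ by continuity.

Finally, (7.1) with $a=b$ shows that the monotone function $a\mapsto D(a,a)$ is locally constant. By (5.1) it tends to zero as $a\to0$. Therefore $D=0$.

### 7.4 The spectral gap

Every subsequential limit $D$ vanishes. By (4.3), for each $\tau>0$ the mean of $\phi$ over $[-\tau R^2,0]$ is $R\int w(r)\,d\cdot r\,dr+o(R)$.

Put $L=R/4$. The constant in (4.4) does not depend on $\tau$. Letting $R\to\infty$ and then $\tau\to0$, we obtain
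$$\phi(-L)\ge R\int w(r)\,d\cdot r\,dr-o(R).$$
Choose $w$ supported where all $r_j>1$. Deficits are nonnegative up to $o(1)$. So (4.3) and (2.6) show that, with $\nu_{-L}$-probability tending to one,
$$\nu_{-L}\big(B(x,2e^{-R})\big)\le e^{-R\dim M+o(R)}.\tag{7.3}$$

Let $f\in C_c^\infty(\mathcal H)$, and put
$$\Phi(x)=\int_0^1f(g_Lu_sx)\,ds-\mu_M(f).$$
Polynomial decay of correlations gives $\|\Phi\|_{L^2(\mu)}^2\lesssim e^{-\kappa L}$ for some $\kappa>0$. The Lipschitz constant of $\Phi$ is $O(e^{2L})=o(e^R)$. So, for each $\delta>0$, the part of $\{|\Phi|>\delta\}$ in a given compact set is covered by $O(e^{R\dim M-\kappa L})$ balls of radius $e^{-R}$.

By (7.3) and tightness, $\nu_{-L}\{|\Phi|>\delta\}\to0$. By $U$-invariance,
$$\nu(f)-\mu_M(f)=\int\Phi\,d\nu_{-L}\longrightarrow0 .$$
Hence $\nu=\mu_M$. ∎

## 8. Rank one

Now $H=K$, and the group $G\ltimes(K\otimes\mathbb R^2)$ acts locally simply transitively on $M$. For $w\in K$, let $\mathrm{Rel}_w$ be translation by $w\otimes e_1$. Rel translations are continuous on an open domain. On surfaces without horizontal saddle connections, the maps $\mathrm{Rel}_w$ form an action of $K$ that commutes with $U$ and satisfies $g_t\mathrm{Rel}_w=\mathrm{Rel}_{e^tw}g_t$ [BSW]. They preserve $\mu_M$.

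**Proposition 8.1.** *Let $\nu$ be an ergodic $U$-invariant probability measure on $M$ without horizontal saddle connections. Then $\nu=\mathrm{Rel}_w\nu'$, where $w\in K$ and $\nu'$ is invariant under $U$ and under some $g_a$ with $a>0$.*

*Proof.* It suffices to show that $\nu$ is invariant under some $g_a\mathrm{Rel}_v$ with $a\ne0$, since such an element is Rel-conjugate to $g_a$. We may work with an ergodic lift of $\nu$ to the manifold cover. Suppose that there is no such element.

Let $Z\subset K$ be the largest subspace preserving $\nu$, and put $m=\dim Z$. Let $\Omega$ be a compact set of uniformly generic points with $\nu(\Omega)>3/4$.

*Shearing.* For nearby $x,y\in\Omega$, write $y=q\,\mathsf n(c,w)\,x$. Here $q=u_bg_a\mathrm{Rel}_{w'}$, and $\mathsf n(c,w)$ is the product of $\begin{pmatrix}1&0\\c&1\end{pmatrix}$ and translation by $w\otimes e_2$. With $s'=e^{2a}s/(1-cs)-b$, a matrix computation gives
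$$u_{s'}y=g_a\mathrm{Rel}_{w'}\begin{pmatrix}(1-cs)^{-1}&0\\c&1-cs\end{pmatrix}\big(u_sx+sw\otimes e_1+w\otimes e_2\big).\tag{8.1}$$

Take a sequence of such pairs whose distances tend to zero, with $(c,w)\ne0$. Put $S=|(c,w)|^{-1}$, and assume that $S\cdot(c,w)\to(\bar c,\bar w)$. Let $s=\rho S$, with $\rho$ uniform in $[0,1/2]$.

By uniform genericity, the joint laws of $(u_sx,\rho)$ and of $(u_{s'}y,\rho)$ both converge to the product of $\nu$ and the uniform measure. The map in (8.1) is continuous at almost every point of the limit. So, for all $\rho\in[0,1/2]$, the measure $\nu$ is invariant under
$$\mathrm{diag}\big((1-\rho\bar c)^{-1},1-\rho\bar c\big)\,\mathrm{Rel}_{\rho\bar w}.$$
By our assumption, $\bar c=0$ and $\bar w\in Z$.

Cover $\Omega$ by finitely many small charts $\{q\,\mathsf n(c,w)\,o\}$. In a small chart, the $\mathsf n$-component of the displacement between two points equals the difference of their coordinates $(c,w)$, up to a small relative error. It follows that in each chart the coordinates $(c,w)$ of the points of $\Omega$ lie on a Lipschitz graph over a subset of $Z$.

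*Counting.* Such a graph is covered by $O(e^{mt})$ balls of radius $e^{-t}$. Fix a small $\delta>0$. Then $\Omega$ is covered by $O(e^{(m+1)t})$ sets in which $q$ is small, $c$ varies by $\delta e^{-2t}$, and $w$ varies by $\delta e^{-t}$.

By nondivergence, there is a compact set $\Omega'$ with $g_{-t}\nu(\Omega')\ge1/2$ for all $t$. Suppose that the $g_{-t}$-image of one of our sets meets $\Omega'$. That image lies in a small embedded chart. It has width $O(e^{-2t})$ along $U$, and width $O(e^{-t})$ along real Rel. It therefore has $\gtrsim e^{(m+2)t}$ disjoint translates under $U\times Z$.

The measure $g_{-t}\nu$ is invariant under $U\times Z$, so this image has measure $O(e^{-(m+2)t})$. Summing over our sets gives
$$\tfrac14\le\nu(\Omega\cap g_t\Omega')=O(e^{-t}),$$
a contradiction. ∎

*Proof of Theorem D in rank one.* Surfaces with a horizontal saddle connection diverge under $g_{-t}$, so they are null for a tame measure. Apply Proposition 8.1 to each ergodic component.

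The backward Cesàro averages of a component $\mathrm{Rel}_w\nu'$ converge to $\frac1a\int_0^ag_t\nu'\,dt$. By Lemma 2.1(1), these limits integrate to $\mu_M$. The measure $\mu_M$ is $U$-ergodic by the Mautner phenomenon, so $\nu'=\mu_M$ for almost every component. Since $\mu_M$ is Rel-invariant, almost every component equals $\mu_M$. ∎

## 9. Proofs of Theorems A, B and C

**Proposition 9.1.** *Let $t_n\to\infty$ and $x_n\in M$. Suppose that $\log f_N(x_n)=o(t_n)$ for every affine invariant $N\subsetneq M$, including $N=\emptyset$. Then the arcs $\{g_{t_n}u_sx_n\}_{0\le s\le1}$ equidistribute to $\mu_M$.*

*Proof.* By (2.1), for every fixed $a\in\mathbb R$,
$$\limsup_n\int_0^1f_N(g_{a+t_n}u_sx_n)\,ds\le C_N .$$
So every limit $\nu$ of the arcs is a probability measure, and it is $U$-invariant. For all $a$ and $T$, it satisfies $\int\zeta\,d(g_a\nu)\le C_\emptyset$ and
$$g_a\nu\big(\overline{\{f_N\le T\}}\big)\ge1-C_N/T.\tag{9.1}$$
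Thus $\nu$ is $M$-tame, and Theorem D applies. ∎

**Proof of Theorem B.** For (1), take $x_n=x$ in Proposition 9.1. Other intervals reduce to $[0,1]$ by moving $x$ in its orbit.

For $|\theta|<\pi/2$ we have
$$r_\theta=\begin{pmatrix}\cos\theta&0\\\sin\theta&\sec\theta\end{pmatrix}u_{-\tan\theta}.$$
The conjugate of the first factor by $g_t$ converges to a diagonal matrix, which preserves $\mu_M$. Subdividing $I$ into short intervals, and rotating $x$ when necessary, proves the assertion for circle arcs.

For (2), we first show that $\log f_N(g_{-t}x)=o(t)$ for each $N\subsetneq M$. Otherwise, by the bound $f_N(gx)\lesssim\|g\|^Cf_N(x)$, there would be $\delta>0$ and arbitrarily late intervals $[t,(1+\delta)t]$ on which $f_N$ is exponentially large. During these intervals the ray avoids any given compact subset of $M\setminus N$, contradicting equidistribution.

Now apply Proposition 9.1 to
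$$\{u_sx\}_{0\le s\le e^{2t}}=\{g_tu_s(g_{-t}x)\}_{0\le s\le1}.$$
For every $x$, the geodesic ray in almost every direction equidistributes to $\mu_M$ [CE]. This gives the last assertion. ∎

**Proof of Theorem A.** By ergodicity and countability, $\nu$-almost every point has the same $G$-orbit closure $M$. The measure $\nu$ is an average of unit horocycle arcs, so B(1) gives $g_t\nu\to\mu_M$ as $t\to+\infty$.

Call an affine invariant $N\subseteq M$ *attracting* if $f_N(g_{-t}x)\to\infty$ as $t\to\infty$, for $\nu$-a.e. $x$. The manifold $M$ is attracting, since $f_M=\infty$ on it. The empty set is not attracting, by nondivergence.

Suppose that $N'$ is not attracting. Then some $\nu$-generic point $x$ has $f_{N'}(g_{-t_n}x)$ bounded along a sequence $t_n\to\infty$. The arcs $\{g_{t_n}u_sg_{-t_n}x\}_{0\le s\le1}$ converge to $\nu$. As in the proof of Proposition 9.1, the bound (9.1) holds for $\nu$ and $N'$. Taking $N'=\emptyset$ also gives $\sup_a\int\zeta\,d(g_a\nu)<\infty$.

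Choose an attracting $N$ of least dimension. Every limit of $g_{-t}\nu$ as $t\to\infty$ is a $U$-invariant probability measure supported on $N$. It inherits the bound on $\zeta$, and it inherits (9.1) for every $N'\subsetneq N$. So it is $N$-tame, and equals $\mu_N$ by Theorem D.

If $N=M$, then $\nu$ itself is $M$-tame, and so $\nu=\mu_M$.

If $M$ has rank one, write $\nu=\mathrm{Rel}_w\nu'$ as in Proposition 8.1. Then $g_{-na}\nu=\mathrm{Rel}_{e^{-na}w}\nu'\to\nu'$ as $n\to\infty$. Hence $\nu'=\mu_N$. ∎

**Proof of Theorem C.** Put $M=\overline{Gx}$. By [EMa, §5], the number of saddle connections of bounded length has a bounded $(1+\delta)$-th moment on the circles $\{g_tr_\theta x\}$, for some $\delta>0$. The same then holds on horocycle arcs.

At $\mu_M$-almost every surface, parallel saddle connections remain parallel throughout a neighbourhood in $M$. So Siegel–Veech transforms of continuous compactly supported functions are $\mu_M$-a.e. continuous. By B(1) and uniform integrability, their circle averages converge to their $\mu_M$-integrals. The counting argument of Eskin and Masur [EMa] turns this convergence into exact quadratic asymptotics. The constants are the Siegel–Veech constants of $M$.

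For the gaps, let $\mathscr S(y)$ be the set of slopes of the saddle connections of $y$ with horizontal component in $(0,1]$. For a bounded continuous function $\chi\ge0$, put
$$\Phi_\chi(y)=\sum_{\varsigma\in\mathscr S(y)\cap[0,1]}\chi(\varsigma^+-\varsigma),$$
where $\varsigma^+$ is the next element of $\mathscr S(y)$. This next element exists for $\mu_M$-a.e. $y$, by Poincaré recurrence for the lower unipotent flow. The function $\Phi_\chi$ is $\mu_M$-a.e. continuous. It is bounded by a multiple of the number of saddle connections of length at most $2$.

Let
$$y_s=\begin{pmatrix}T^{-1}&0\\0&T\end{pmatrix}\begin{pmatrix}1&0\\-s&1\end{pmatrix}x .$$
The set $\mathscr S(y_s)$ consists of the numbers $T^2(\varsigma-s)$, where $\varsigma$ runs over the slopes on $x$ with horizontal component in $(0,T]$. By B(1), conjugated by a quarter turn, and by uniform integrability,
$$\int_I\Phi_\chi(y_s)\,ds\longrightarrow|I|\int\Phi_\chi\,d\mu_M .$$

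Each slope contributes to the integral on an $s$-interval of length $T^{-2}$. Comparing with slightly larger and slightly smaller intervals, we obtain
$$T^{-2}\sum_i\chi\big(T^2(s_{i+1}-s_i)\big)\longrightarrow|I|\int\Phi_\chi\,d\mu_M .$$
Divide by the case $\chi=1$. The limiting gap distribution is
$$\chi\longmapsto\int\Phi_\chi\,d\mu_M\Big/\int\Phi_1\,d\mu_M ,$$
which depends only on $M$. ∎
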